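\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.66cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\px}{\mathsf{x}}
\newcommand{\py}{\mathsf{y}}
\newcommand{\pz}{\mathsf{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PCP}{\mathcal{P}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bt}{bot}

\begin{document}

\title{Undecidability in walk systems and the Post correspondence problem for three pairs of words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Post correspondence problem has been known since 1982 to be decidable for 2 pairs of words, and Halava and Salo recently proved it undecidable for 4 pairs. We settle the last case by proving it undecidable for 3 pairs. The proof goes through walks on the integers in which the current height is repeatedly tested against the height at another time. We show that such walks simulate Turing machines, and that three pairs of non-empty binary words can enforce all of the tests.

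The same construction shows that the infinite Post correspondence problem is undecidable for 3 pairs, which is also optimal. As applications, matrix mortality is undecidable for four $3\times3$ matrices and for two $9\times9$ matrices, and scalar reachability is undecidable for two $5\times5$ matrices.
\end{abstract}

\section{Introduction}
Post's correspondence problem~\cite{Post} is a standard starting point for undecidability proofs, and the number of pairs of words it needs governs the bounds in many of them. Ehrenfeucht, Karhum\"aki and Rozenberg~\cite{EKR} proved the problem decidable for 2 pairs (see also~\cite{HHH}). Undecidability was shown for 10 pairs by Claus~\cite{Claus}, for 9 by Pansiot~\cite{Pansiot}, and for 7 by Matiyasevich and S\'enizergues~\cite{MS}. Neary proved binary tag systems universal and used them to lower the bound again. His preprint~\cite{Neary13} states the result for 4 pairs, while the published version~\cite{Neary15} uses 5 pairs (see also~\cite{Halava26}). Halava and Salo~\cite{HS} have now established undecidability for 4 pairs, again by way of binary tag systems.

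Here we prove that the problem is undecidable for 3 pairs (Theorem~\ref{thm:PCP}). Hence the problem for $n$ pairs is decidable if and only if $n\leqslant2$. We obtain the same threshold for the variant that asks for an infinite solution. That variant is decidable for 2 pairs~\cite{HHK}, and the best published undecidability bound known to us is 8 pairs~\cite{DL,FH}.

We take two ideas from Neary~\cite{Neary13}. The first is to store a whole program in one long word and to address it by the offset at which the word is read. The second is to count skipped symbols with a run of zeros whose length is checked elsewhere in the match. The reductions in~\cite{Neary13,Neary15,HS} spend four pairs on reading or skipping each of two tag symbols. We keep both skipping pairs but only one reading pair, and we allow two different distances between consecutive reads. This no longer simulates a tag system. The data is now the sequence of distances, and the only test available is that every read lands on a readable symbol. We view the sequence of distances as a walk on the integers. For suitable word lengths, the offset of each read reveals the height of the walk at two different times, modulo a constant, together with the exact difference of these heights. This is enough to check one row of a cellular automaton against the previous row.

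Standard reductions~\cite{Paterson,HH01,CK,HH07,CHHN} turn bounds for the correspondence problem into bounds for problems about integer matrices. With 4 pairs they give undecidability of mortality for five $3\times3$ or two $12\times12$ matrices, and of scalar reachability for two $7\times7$ matrices. With 3 pairs these become four $3\times3$, two $9\times9$, and two $5\times5$ matrices. In a different direction, mortality was recently shown undecidable in dimension two, using 5799 matrices~\cite{QSDL}.

Our proofs assume only the undecidability of the halting problem for Turing machines on a blank tape.

\section{Preliminaries}
We write $a\bmod n$ for the remainder in $\{0,\ldots,n-1\}$. Our constructions depend on an even integer $m\geqslant2$, from which we define
\begin{equation}\label{eq:constants}
N=8m+1,\qquad L=N+m,\qquad F=L+1=9m+2,\qquad H=NF.
\end{equation}
Note that $F$ is even, $\gcd(m,N)=1$ and $\gcd(L,H)=1$.

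\subsection{Walk systems}
Let $T=T_1T_2\ldots$ be a word over $\{X,Y\}$ of length $n$, where $1\leqslant n\leqslant\infty$. We read $X$ as a step up by $N$ and $Y$ as a step down by $m$, starting from $0$. If $y_j$ is the number of $Y$ symbols in $T_1\ldots T_j$, then the \emph{height} at time $j$ is
\begin{equation}\label{eq:height}
h_j=N(j-y_j)-my_j=Nj-Ly_j .
\end{equation}
We call $T$ a \emph{closed walk} if $n$ is finite and $h_n=0$, and an \emph{infinite walk} if $n=\infty$. A \emph{walk} is either of these. For $0\leqslant j<n$ the \emph{rear index} and the \emph{difference} at time $j$ are
\[
i(j)=j-\left\lceil \frac{Lh_j}{H}\right\rceil\qquad\text{and}\qquad \Delta_j=h_j-h_{i(j)},
\]
and the \emph{state} at time $j$ is $(h_j\bmod H,\;\Delta_j)$. One may picture a second head that follows the walk with a delay proportional to the current height. In particular $i(j)<j$ whenever $h_j>0$. Lemma~\ref{lem:rear} below shows that $\Delta_j$ is always defined.

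\begin{definition}
A walk system is a pair $(m,R)$, where $m\geqslant2$ is even and
\[
R\subseteq\{0,\ldots,H-1\}\times\{-3H,\ldots,3H\}.
\]
A walk of length $n$ is valid for $R$ if its state lies in $R$ at every time $0\leqslant j<n$.
\end{definition}

For example, $m=2$ gives $N=17$, $L=19$ and $H=340$. The closed walk $XXY^{17}$ has heights $0,17,34,32,30,\ldots,0$. At time $3$ its rear index is $1$ and its state is $(32,15)$.

It is useful to write $i(j)=\lfloor\tau_j/H\rfloor$, where by~\eqref{eq:height}
\begin{equation}\label{eq:tau}
\tau_j=Hj-Lh_j=h_j+FLy_j .
\end{equation}

\begin{lemma}\label{lem:rear}
In a walk of length $n$ the rear index is non-decreasing, and $0\leqslant i(j)<n$ for $0\leqslant j<n$. It is unbounded if $n=\infty$. Also $\Delta_0=0$, and $|\Delta_{j+1}-\Delta_j|\leqslant3N$ whenever $j+1<n$.
\end{lemma}
\begin{proof}
We have $\tau_0=0$. A step $X$ adds $N$ to $\tau_j$ and a step $Y$ adds $H+mL$. Both numbers lie strictly between $0$ and $2H$. So $\tau_j$ is strictly increasing and the rear index advances by at most $2$ per step. In a closed walk $\tau_j<\tau_n=Hn$ for $j<n$. The last claim follows because each step changes the height by at most $N$.
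\end{proof}

\subsection{Triangular automata}
We simulate cellular automata in the following form, which is essentially that of Korec's generalized Pascal triangles~\cite{Korec}.

\begin{definition}
A triangular automaton $\A$ consists of a finite alphabet $\Sigma$, a symbol $\bot\in\Sigma$, a border symbol $\#\notin\Sigma$, and a map $f:(\Sigma\cup\{\#\})^2\to\Sigma$ such that $f(u,v)=\bot$ whenever $u=\bot$ or $v=\bot$.
\end{definition}
The \emph{cells} of $\A$ are the pairs $(k,p)$ with $1\leqslant p\leqslant k$, and $k$ is the \emph{row} of the cell. Cell $(k,p)$ holds the symbol
\[
\sigma_{k,p}=f(\sigma_{k-1,p-1},\sigma_{k-1,p}),
\]
where $\sigma_{k',p'}=\#$ if $(k',p')$ is not a cell. We say that $\A$ \emph{halts} if some cell holds $\bot$. The next lemma is standard.

\begin{lemma}\label{lem:TM}
It is undecidable whether a triangular automaton halts.
\end{lemma}
\begin{proof}
Let $M$ be a Turing machine with blank symbol $\square$, started on square $0$ of a blank two-way tape. Let $\Gamma$ consist of the tape symbols and the pairs (state, tape symbol). The next content of a square is a function $\delta:\Gamma^3\to\Gamma$ of the current contents of that square and its two neighbours. Take $\Sigma=\Gamma\cup\Gamma^2\cup\{\bot\}$ and let $f(\#,\#)$ be the initial content of square $0$. Define $f$ on other arguments as follows.

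If $u,v\in\Gamma\cup\{\#\}$ and neither carries the halting state, then $f(u,v)$ is the pair $[u,v]\in\Gamma^2$, with $\#$ read as $\square$. If $u,v\in\Gamma^2\cup\{\#\}$, read $\#$ as $[\square,\square]$ and set $f([\gamma_1,\gamma_2],[\gamma_3,\gamma_4])=\delta(\gamma_1,\gamma_2,\gamma_4)$. All other values are $\bot$.

By induction, until $M$ halts, row $2t+1$ lists squares $-t,\ldots,t$ at time $t$, and row $2t+2$ lists the adjacent pairs among squares $-t-1,\ldots,t+1$. So $\bot$ appears if and only if $M$ halts.
\end{proof}

\section{Simulating triangular automata with walk systems}\label{sec:simulation}

\begin{theorem}\label{thm:walks}
Given a triangular automaton $\A$ one can compute walk systems $(m,R)$ and $(m,R')$ such that
\begin{itemize}
\item[(i)] some closed walk is valid for $R$ if and only if $\A$ halts;
\item[(ii)] some infinite walk is valid for $R'$ if and only if $\A$ does not halt.
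\end{itemize}
\end{theorem}

\subsection{Encoding used by the walk systems}
Let $m=2(|\Sigma|+1)^2$, so that $m\geqslant8$. Assign to the pairs $(u,v)\in(\Sigma\cup\{\#\})^2$ distinct even numbers $c(u,v)$ with $4m\leqslant c(u,v)\leqslant5m$. We call these numbers \emph{codes}, and write $c_\bot=c(\bot,\bot)$. The \emph{value} of the code $c(u,v)$ is $f(u,v)$, and the value of $\#$ is $\#$. The code of cell $(k,p)$ is
\[
c_{k,p}=c(\sigma_{k-1,p-1},\sigma_{k-1,p}),
\]
and we put $c_{k,p}=\#$ if $(k,p)$ is not a cell. In both cases $c_{k,p}$ has value $\sigma_{k,p}$.

If $\sigma_{k,p}=\bot$, then $\sigma_{k+l,p}=\cdots=\sigma_{k+l,p+l}=\bot$ for all $l\geqslant0$. So if $\A$ halts, its rows contain arbitrarily long stretches of consecutive cells with code $c_\bot$. If $\A$ does not halt, no cell has this code.

Since $\gcd(m,N)=1$, every integer is congruent modulo $H$ to exactly one number $N\ell-md$ with $0\leqslant\ell<F$ and $0\leqslant d<N$. We call $\ell$ its \emph{lane} and $d$ its \emph{depth}.

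Table~\ref{tab:e} defines numbers $e_d(c')$ for $d\in\{1,N-1\}$, where $c'$ is a code or $\#$. They all lie strictly between $0$ and $H$. If $c'$ is a code, then $e_d(c')$ has lane $c'$, and its depth, $L+2-c'$ or $L-c'$, lies between $4m+1$ and $5m+3$. The numbers $e_d(\#)$ have depth $0$. So $e_1$ and $e_{N-1}$ are both injective.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
 & $c'$ a code & $c'=\#$\\ \hline
$e_1(c')$ & $Nc'-m(L+2-c')$ & $2N$\\
$e_{N-1}(c')$ & $Nc'-m(L-c')$ & $H-N$
\end{tabular}
\caption{The heights, modulo $H$, that the simulation expects at the rear index.}\label{tab:e}
\end{table}

Let $0\leqslant g<H$ have lane $\ell$ and depth $d$, and let $|\Delta|\leqslant3H$. We put $(g,\Delta)$ in $R$ if it satisfies both of the following rules.
\begin{description}
\item[Rule 1.] If $d\neq0$ then $\ell$ is even.
\item[Rule 2.] If $d\in\{1,N-1\}$ then at least one of these holds:
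\begin{itemize}
\item[(a)] $\ell$ is a code $c(u,v)$, and $\Delta=H+N\ell-md-e_d(c')$ for some $c'$ whose value is $u$ if $d=1$, and is $v$ if $d=N-1$;
\item[(b)] $g-\Delta$ has lane $c_\bot$ and non-zero depth;
\item[(c)] $\Delta<0$.
\end{itemize}
\end{description}
The set $R'\subseteq R$ is defined in the same way, except that in Rule~2 we require that (a) holds and that $\ell\neq c_\bot$.

\subsection{The simulation algorithm}

\subsubsection{Blocks and climbs}
Consider a walk whose states satisfy Rule~1. A step $X$ keeps the depth and, as $F$ is even, changes the parity of the lane. A step $Y$ adds $1$ to the depth modulo $N$. The walk starts at depth $0$, and can only end at depth $0$. So $X$ is used only at depth $0$, and the walk has the form
\[
X^{*}\,Y^N\,X^{*}\,Y^N\,X^{*}\ldots
\]
We call the factors $Y^N$ \emph{blocks} and number them from $1$. The possibly empty run of $X$ symbols after block $t$ is \emph{climb} $t$, and the initial run is climb $0$.

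Let $Na_t$ be the height at the start of block $t$, and put $a_0=m$. Then $a_t$ is an even integer and $a_t\geqslant a_{t-1}-m$. By~\eqref{eq:height}, block $t$ starts at time $b_t=a_t+(t-1)L$, and the heights are
\begin{align}
h_{b_t+d}&=Na_t-md &&\text{for } 0\leqslant d\leqslant N &&\text{(block $t$)},\label{eq:block}\\
h_{tL+a}&=Na &&\text{for } a_t-m\leqslant a\leqslant a_{t+1} &&\text{(climb $t$, if block $t+1$ exists)}.\label{eq:climb}
\end{align}
The \emph{lane} of block $t$ is $a_t\bmod F$. Rule~2 applies exactly at the times $b_t+1$ and $b_t+N-1$, which we call the \emph{entry} and the \emph{exit} of block $t$.

\begin{lemma}\label{lem:indices}
Let $\varepsilon=mL/H$, so that $0<\varepsilon<1/8$. The rear indices at the entry and at the exit of block $t$ are, respectively,
\[
(t-1)L+1+\left\lfloor\frac{a_t}{F}+\varepsilon\right\rfloor
\qquad\text{and}\qquad
tL-1+\left\lfloor\frac{a_t-m}{F}-\varepsilon\right\rfloor .
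\]
If $a_t=kF+c$ with $c$ a code, then both floors equal $k$.
\end{lemma}
\begin{proof}
For $j=b_t+d$, Equations~\eqref{eq:tau} and~\eqref{eq:block} give $\tau_j/H=(t-1)L+a_t/F+d(1+\varepsilon)$. Put $d=1$ and $d=N-1$, and use $N(1+\varepsilon)=L-m/F$. For a code $c$ we have $c/F<5/9$ and $(c-m)/F\geqslant3/11$, which gives the last claim.
\end{proof}

Suppose that $a_t=kF+c(u,v)$, and let $j=b_t+d$ be the entry or the exit of block $t$. Then $h_j=kH+Nc(u,v)-md$, so condition (a) says precisely that
\begin{equation}\label{eq:condition a}
h_{i(j)}=(k-1)H+e_d(c')
\end{equation}
for some $c'$ of value $u$ (at the entry) or of value $v$ (at the exit).

\subsubsection{Algorithm overview}
We list the cells row by row, giving cell $(k,p)$ the number $t(k,p)=k(k-1)/2+p$, and we use one block per cell. Block $t=t(k,p)$ is \emph{canonical} if
\[
a_t=kF+c_{k,p}.
\]
Any two codes differ by at most $m$, so there is an infinite walk with infinitely many blocks, all of them canonical. We call it the \emph{canonical walk}. All heights in a canonical block of row $k$ lie strictly between $kH$ and $(k+1)H$. Hence $\lfloor h_j/H\rfloor$ is non-decreasing along the canonical walk.

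Between rows the canonical walk rises by about $H$. This lengthens the delay of the rear index by about $L$ steps, which is the time taken by one cell, so the delay keeps pace with the growing rows. At the entry of a block the rear index is inside the block of its left parent, and at the exit it is inside the block of its right parent. A missing parent shows up as a long climb. Condition (a) compares the lane of the block with what is found at these two places.

Conditions (b) and (c) cannot be used until the code $c_\bot$ has appeared. After that, (b) lets the walk fall until its difference is negative, and (c) lets it continue down to height $0$.

\subsection{Correctness of the simulation}
We first compute what is found at the rear index.

\begin{lemma}\label{lem:parents}
Let $t=t(k,p)$. Suppose that blocks $1,\ldots,t-1$ are canonical and that $a_t=kF+c$ for some code $c$. Then
\[
h_{i(j)}=\begin{cases}(k-1)H+e_1(c_{k-1,p-1})&\text{if $j$ is the entry of block $t$},\\
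(k-1)H+e_{N-1}(c_{k-1,p})&\text{if $j$ is the exit of block $t$}.\end{cases}
\]
When the parent $(k-1,p-1)$ or $(k-1,p)$ in question is a cell, $i(j)$ lies in its block.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:indices} the two rear indices are $i_1=(t-1)L+k+1$ and $i_2=tL+k-1$. Cell $(k-1,p')$ has number $t-k+1+p'-p$, so its block starts at time
\[
(t-1+p'-p)L+k-1+c_{k-1,p'}.
\]
If $p>1$, then $i_1$ is therefore $L+2-c_{k-1,p-1}$ steps into the block of $(k-1,p-1)$. If $p<k$, then $i_2$ is $L-c_{k-1,p}$ steps into the block of $(k-1,p)$. In both cases~\eqref{eq:block} gives the stated height.

For the border cases put $s=t-k$. If $p=1$, then $i_1=sL+(k-1)F+2$. Here either $k\leqslant2$ and $s=0$, or climb $s$ leads from row $k-2$ to row $k-1$. So $a_s-m\leqslant(k-1)F+2\leqslant a_{s+1}$, and~\eqref{eq:climb} gives $h_{i_1}=(k-1)H+2N$. If $p=k$, then $i_2=sL+kF-1$ and climb $s$ leads to the first block of row $k$. So $a_s-m\leqslant kF-1\leqslant a_{s+1}$, and $h_{i_2}=kH-N$.
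\end{proof}

\begin{lemma}\label{lem:canonical}
The canonical walk is valid for $R$. If $\A$ does not halt, it is also valid for $R'$.
\end{lemma}
\begin{proof}
Rule~1 holds because each $a_t$ is even. Condition (a) holds at every entry and exit by Lemma~\ref{lem:parents} and~\eqref{eq:condition a}. If $\A$ does not halt, no block has lane $c_\bot$.

It remains to bound $\Delta_j$. Let $k=\lfloor h_j/H\rfloor$. As $i(j)\leqslant j$, we have $0\leqslant h_{i(j)}<(k+1)H$. If $k\geqslant2$, then $j$ comes after the exit of the last block of row $k-1$. At that exit the height at the rear index exceeded $(k-2)H$, by Lemma~\ref{lem:parents}. The rear index is non-decreasing, so $h_{i(j)}\geqslant(k-2)H$. In all cases $|\Delta_j|\leqslant3H$.
\end{proof}

The next lemma shows that a valid walk cannot depart from the computation of $\A$ before $\A$ halts. The case $t=1$ rules out false starts.

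\begin{lemma}\label{lem:forced}
Let a walk with at least $t$ blocks be valid for $R$. If blocks $1,\ldots,t-1$ are canonical and none of them has lane $c_\bot$, then block $t$ is canonical.
\end{lemma}
\begin{proof}
Write $t=t(k,p)$. Let $j=b_t+1$ be the entry of block $t$ and let $i=i(j)$. Note that $a_t\geqslant a_{t-1}-m\geqslant0$.

\emph{Step 1: conditions (b) and (c) fail at the entry.} If $a_t=0$, then $t=1$ and $i=j=1$. So $\Delta_j=0$ and $h_i$ has lane $0$, and both conditions fail. Otherwise $a_t\geqslant2$, and Lemma~\ref{lem:indices} gives
\[
j-i=a_t-\lfloor a_t/F+\varepsilon\rfloor\geqslant2 .
\]
Thus $i<b_t$. So either $h_i$ has depth $0$ or it has the lane of an earlier block, and (b) fails.

For (c) we show that $h_i<h_j=Na_t-m$. If $t>1$, let $k_0$ be the row of block $t-1$. If $t=1$ or $a_t\geqslant(k_0+1)F$, then all heights before time $b_t$ are at most $N(a_t-1)<h_j$. In the remaining case let climb $s$ be the climb that leads to the first block of row $k_0$. Then $t-1\leqslant s+k_0$, and by Lemma~\ref{lem:indices}
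\[
i\leqslant(t-1)L+k_0+2\leqslant sL+k_0F+2 .
\]
By~\eqref{eq:climb} the time on the right lies in climb $s$ and has height $k_0H+2N$. No earlier height is larger. Since $a_t\geqslant a_{t-1}-m\geqslant k_0F+3m$, we again have $h_i<h_j$.

\emph{Step 2: block $t$ is at the height of row $k$.} By Step~1, condition (a) holds at the entry. So $a_t=k'F+c(u,v)$ for some $k'\geqslant0$ and some $u,v$. By Lemma~\ref{lem:indices} and~\eqref{eq:condition a},
\[
i=(t-1)L+k'+1\qquad\text{and}\qquad h_i=(k'-1)H+e_1(c'),
\]
where $c'$ has value $u$. In particular
\begin{equation}\label{eq:band}
(k'-1)H<h_i<k'H .
\end{equation}
Now put $s=t-k'$. Equation~\eqref{eq:height} gives $Ly_i=Ni-h_i=LNs+2N-e_1(c')$. Hence $y_i=Ns$ if $c'=\#$, and $y_i=Ns+m+2-c'$ if $c'$ is a code. In both cases $N(s-1)<y_i\leqslant Ns$. So $s\geqslant0$, and time $i$ lies in block $s$ or in climb $s$.

Suppose that $k'>k$. Then $s+1\leqslant t-k$, so block $s+1$ is a canonical block in a row before row $k$. As $i\leqslant b_{s+1}$, we get $h_i<kH\leqslant(k'-1)H$, contrary to~\eqref{eq:band}.

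Suppose that $k'<k$. If $k'=0$ then $s=t$. Otherwise $t(k-1,1)\leqslant t-k+1\leqslant s<t$, so block $s$ is a canonical block in row $k-1$ or $k$. Either way $a_s\geqslant k'F+4m$. So $h_i\geqslant N(a_s-m)>k'H$, again contrary to~\eqref{eq:band}. Therefore $k'=k$.

\emph{Step 3: block $t$ has the correct code.} Lemma~\ref{lem:parents} now applies. Since $e_1$ is injective, $c'=c_{k-1,p-1}$, and so $u=\sigma_{k-1,p-1}$. At the exit, the height at the rear index is $(k-1)H+e_{N-1}(c_{k-1,p})$. This is below $kH$, so (c) fails. It has depth $0$ or the lane of an earlier block, so (b) fails. Thus (a) holds, and the injectivity of $e_{N-1}$ gives $v=\sigma_{k-1,p}$. Hence $c(u,v)=c_{k,p}$.
\end{proof}

It remains to bring the walk back to height $0$ after $\A$ halts. The delay of the rear index may then be very long, so the walk has to descend slowly to keep its difference bounded.

\begin{lemma}\label{lem:descent}
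If $\A$ halts, then some closed walk is valid for $R$.
\end{lemma}
\begin{proof}
Choose $k$ and $p$ such that $(k-1,p),\ldots,(k-1,p+F)$ are all cells with code $c_\bot$, and let $t=t(k,p)$. Let $q_1$ be the integer with $a_t-m\leqslant mq_1<a_t$. Follow the canonical walk to the end of block $t$, and climb to height $Nmq_1$. Then, for $q=q_1,q_1-1,\ldots,1$ in turn, append \emph{stage} $q$, which is the word
\[
(Y^NX^m)^{n_q}\,Y^N,\qquad\text{where}\quad
n_q=\begin{cases}0&\text{if } mq>(k-1)F\quad\text{(a \emph{fast} stage)},\\[2pt]
\left\lfloor\frac{m(q-1)}{4L}\right\rfloor&\text{if } mq\leqslant(k-1)F\quad\text{(a \emph{slow} stage)}.\end{cases}
\]
Stage $q$ goes from height $Nmq$ to height $Nm(q-1)$ and stays between these two heights. So the walk is closed. It satisfies Rule~1 because $mq$ is even. All its heights are less than $(k+1)H$, and all but the first and last are positive, so $i(j)<j$ for $0<j<n$.

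Up to the end of block $t$ the states are those of the canonical walk, and they lie in $R$ by Lemma~\ref{lem:canonical}. Let $i_0$ be the rear index at the exit of block $t$. At every later time $j$ we have $i_0\leqslant i(j)<j$. By Lemma~\ref{lem:parents} we have $h_{i_0}>(k-1)H$, so all heights from time $i_0$ to the start of stage $q_1$ are at least $(k-1)H$.

\emph{Case 1: the climb after block $t$, and the fast stages.} Here $h_j$ and $h_{i(j)}$ both lie between $(k-1)H-Nm$ and $(k+1)H$, so $|\Delta_j|\leqslant3H$. There are at most $2F/m+1\leqslant F$ fast stages. The $l$th of them is block $t+l$, and $(k-1)F<a_{t+l}<(k+1)F$. For this block both floors in Lemma~\ref{lem:indices} are within $2$ of $k$. So its two rear indices are within $2$ of those of block $t+l=t(k,p+l)$ of the canonical walk.

By Lemma~\ref{lem:parents} the latter indices lie in the blocks of cells $(k-1,p+l-1)$ and $(k-1,p+l)$, at depths between $4m+1$ and $5m+3$. These two blocks belong to our walk and have lane $c_\bot$. Moving an index by at most $2$ leaves it in the same block at non-zero depth. So (b) holds at the entry and the exit of block $t+l$.

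\emph{Case 2: a time $j$ in a slow stage $q$.} All heights from time $i_0$ to the start of stage $q$ are at least $Nmq$. If $n_q=0$, the height decreases strictly during the stage, so $\Delta_j<0$ at non-zero depth and $\Delta_j\leqslant0$ throughout. If $n_q\geqslant1$, then
\[
j-i(j)\geqslant\frac{Lm(q-1)}{F}\geqslant\frac{m(q-1)}{2}\geqslant2n_qL>n_qL+N .
\]
The last quantity is the length of the stage. So $i(j)$ precedes the stage and $h_{i(j)}\geqslant Nmq$. Again $\Delta_j\leqslant0$, with strict inequality at non-zero depth. Thus (c) holds at every entry and exit.

Finally we show that $\Delta_j\geqslant-3H$. If $m(q+8)>(k-1)F$, then $h_j\geqslant Nm(q-1)>(k-2)H$ because $9m<F$, and the bound follows. Otherwise stages $q+8,\ldots,q+1$ exist and are slow. A slow stage $q'$ has length
\[
n_{q'}L+N\geqslant\max\Bigl\{N,\;\frac{m(q'-1)}{4}-m\Bigr\}\geqslant\frac{mq'}{8},
\]
where we use the first term for $q'<10$ and the second for $q'\geqslant10$. So these eight stages have total length at least $mq$. Since $j-i(j)\leqslant mq$, the rear index does not precede them. Hence $h_{i(j)}\leqslant Nm(q+8)$ and $\Delta_j\geqslant-9mN>-H$.
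\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
(i) If $\A$ halts, apply Lemma~\ref{lem:descent}. Suppose that $\A$ does not halt and that some closed walk is valid for $R$. A closed walk is non-empty, so it has a last block, say block $t$. No cell has code $c_\bot$, so by Lemma~\ref{lem:forced} and induction all blocks are canonical. The final height is then at least $N(a_t-m)>0$, a contradiction.

(ii) If $\A$ does not halt, apply Lemma~\ref{lem:canonical}. Conversely, take an infinite walk that is valid for $R'$. If it ended in an infinite climb, then for large $j$ both $j$ and $i(j)$ would lie in that climb, and $\Delta_j=N\lceil Lh_j/H\rceil$ would be unbounded. So it has infinitely many blocks. None has lane $c_\bot$, and $R'\subseteq R$, so all are canonical by Lemma~\ref{lem:forced}. Thus no cell has code $c_\bot$, and $\A$ does not halt.
\end{proof}

\section{The Post correspondence problem for 3 pairs of words}
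We now reduce the existence of a valid walk to the correspondence problem. Lemma~\ref{lem:V} stores the allowed states in a single word. Lemma~\ref{lem:solutions} describes all solutions of our three pairs, and Lemma~\ref{lem:fits} identifies them with valid walks.

\begin{definition}[Post correspondence problem]
An instance is a list of pairs of words $(\tp(a),\bt(a))$, indexed by the letters $a$ of a finite alphabet. We extend $\tp$ and $\bt$ to words by concatenation. The problem asks whether there is a non-empty finite word $w$ with $\tp(w)=\bt(w)$. The infinite Post correspondence problem asks whether there is an infinite word $w$ with this property. In either case we call $w$ a solution.
\end{definition}

Fix any walk system $(m,R)$, with $N,L,F,H$ as in~\eqref{eq:constants}. Give $X$ weight $3$ and $Y$ weight $1$, and let $\wt(S)$ be the total weight of a word $S$. The \emph{position} of a symbol in a word is the weight of the prefix that precedes it.

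For integers $0\leqslant r<H$ and $|\Delta|\leqslant4H$ such that $L$ divides $\Delta-r$, define the even integer
\[
\phi(r,\Delta)=2H+4Hr+\frac{2(\Delta-r)}{L}.
\]
As $L\geqslant19$, the last term has absolute value less than $H$. So $\phi(r,\Delta)$ determines $r$, and hence also $\Delta$. Moreover $H<\phi(r,\Delta)<4H^2-H$. Let
\[
C=\bigl\{\phi(r,\Delta)\;:\;(g,\Delta)\in R,\;\; r=(-Lg)\bmod H,\;\; L\text{ divides }\Delta-r\bigr\}.
\]

\begin{lemma}\label{lem:V}
One can compute a word $V\in\{X,Y\}^*$ of weight $4H^2-2N-3$, beginning with $X$, such that the even positions at which $V$ has a $Y$ are exactly the elements of $C$.
\end{lemma}
\begin{proof}
For $a\geqslant0$ put $O_{4a+1}=(YX)^aY$ and $O_{4a+3}=(YX)^aX$. For each odd $s\geqslant1$ the word $O_s$ has weight $s$, and has $Y$ symbols only at even positions. Let $s_1<\cdots<s_l$ be the elements of $C$, and let $s_{l+1}=4H^2-2N-6$. All these numbers are even and at least $4$, and $s_{l+1}>4H^2-H$. Take
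\[
V=X\,O_{s_1-3}\;Y\,O_{s_2-s_1-1}\;Y\,O_{s_3-s_2-1}\;\cdots\;Y\,O_{s_{l+1}-s_l-1}\;X .
\]
The displayed $Y$ symbols are at positions $s_1,\ldots,s_l$. Each factor $O_s$ starts at an odd position, so every other $Y$ is at an odd position.
\end{proof}

Define the two distinct even numbers
\[
\beta(X)=4HN,\qquad \beta(Y)=4H(H+mL)-2F,
\]
both larger than $2H$. Encode $X$ and $Y$ by $\enc{X}=10^{\beta(X)}$ and $\enc{Y}=10^{\beta(Y)}$, that is, by a $1$ followed by a run of zeros, and extend the encoding to words. Our instance $\PCP$ consists of the three pairs
\begin{equation}\label{eq:pairs}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l}
 & \tp & \bt\\ \hline
\px & 0^{2H}\,1\,0^{\beta(X)-2H} & 000\\
\py & 0^{2H}\,1\,0^{\beta(Y)-2H} & 0\\
\pz & 0^{2H}\,1\,0^{\beta(Y)-2H} & \enc{V}\,10
\end{array}
\end{equation}
The pairs $\px$ and $\py$ skip an $X$ or a $Y$ and record its weight in zeros. The pair $\pz$ reads a $Y$ and writes a copy of $V$.

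For a word $T=T_1T_2\ldots$ over $\{X,Y\}$ of length $1\leqslant n\leqslant\infty$, put
\[
S_T=VT_1\,VT_2\,VT_3\ldots\qquad\text{and}\qquad Z_j=2H+\beta(T_1)+\cdots+\beta(T_j),
\]
where $S_T$ ends with $VT_n$ if $n$ is finite. We say that $T$ \emph{fits} if $S_T$ has a $Y$ at position $Z_j$ for every $0\leqslant j<n$ and, when $n$ is finite, also $\wt(S_T)=Z_n-2H$.

\begin{lemma}\label{lem:solutions}
The instance $\PCP$ has a finite (respectively, infinite) solution if and only if some non-empty finite (respectively, infinite) word $T$ fits.
\end{lemma}
\begin{proof}
Let $\pi$ be the morphism with $\pi(\px)=X$ and $\pi(\py)=\pi(\pz)=Y$. Weights and positions in a word $w$ over $\{\px,\py,\pz\}$ are those of $\pi(w)$. For finite $w$ we have
\begin{equation}\label{eq:top}
\tp(w)\,0^{2H}=0^{2H}\enc{\pi(w)} .
\end{equation}
Every top word contains a $1$, and among the bottom words only $\bt(\pz)$ does. So a finite solution has the form $w=v_0\pz v_1\pz\cdots\pz v_n$ with $n\geqslant1$ and $v_j\in\{\px,\py\}^*$. For every $w$ of this form,
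\begin{equation}\label{eq:bottom}
\bt(w)\,0^{2H}=0^{\wt(v_0)}\;\enc{V}\,1\,0^{\gamma_1}\;\enc{V}\,1\,0^{\gamma_2}\cdots\enc{V}\,1\,0^{\gamma_n},
\end{equation}
where $\gamma_j=\wt(\pz v_j)$ for $j<n$, and $\gamma_n=\wt(\pz v_n)+2H$.

Compare the runs of zeros in~\eqref{eq:top} and~\eqref{eq:bottom}. The two words are equal if and only if $\wt(v_0)=2H$ and there is a word $T$ of length $n$ with $\pi(w)=S_T$ and $\gamma_j=\beta(T_j)$ for all $j$. The conditions on $\wt(v_0)$ and the $\gamma_j$ say exactly that the letters $\pz$ of $w$ are at positions $Z_0,\ldots,Z_{n-1}$ and that $\wt(w)=Z_n-2H$. So a solution yields a word $T$ that fits.

Conversely, let $T$ fit. In $S_T$ replace the $Y$ symbols at positions $Z_0,\ldots,Z_{n-1}$ by $\pz$, the other $Y$ symbols by $\py$, and the $X$ symbols by $\px$. The resulting word meets the above conditions, so it is a solution.

An infinite solution contains infinitely many letters $\pz$, since its top word contains infinitely many ones. The same argument applies, with the final factor $0^{2H}$ omitted from the left sides of~\eqref{eq:top} and~\eqref{eq:bottom}, with $\gamma_j=\wt(\pz v_j)$ for all $j$, and with no condition on the total weight.
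\end{proof}

\begin{lemma}\label{lem:fits}
A non-empty finite or infinite word $T$ fits if and only if it is a walk that is valid for $R$.
\end{lemma}
\begin{proof}
Let $P_i=\wt(VT_1\ldots VT_i)$. We have $\wt(VX)=4H^2-2N$ and $\wt(VY)=4H^2-2N-2$. Recall also that $X$ adds $N$ to $\tau_j$ and $Y$ adds $H+mL$. Therefore
\[
P_i=(4H^2-2N)i-2y_i\qquad\text{and}\qquad Z_j=2H+4H\tau_j-2Fy_j .
\]
For any $i$ and $j$, put $r=\tau_j-Hi$. By~\eqref{eq:height} and~\eqref{eq:tau} we have $h_j-h_i-r=L(Ni+y_i-Fy_j)$. So $L$ divides $h_j-h_i-r$, and
\begin{equation}\label{eq:key}
Z_j-P_i=2H+4Hr+\frac{2(h_j-h_i-r)}{L}.
\end{equation}

If $T$ has finite length $n$, take $i=j=n$. Then $r=-Lh_n$, and~\eqref{eq:key} becomes
\[
Z_n-2H-\wt(S_T)=(2-4HL)h_n .
\]
So the condition on $\wt(S_T)$ holds if and only if $h_n=0$. We may therefore assume that $T$ is a walk, closed or infinite.

Let $0\leqslant j<n$ and suppose that $|\Delta_j|\leqslant4H$. We claim that
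\begin{equation}\label{eq:claim}
S_T\text{ has a $Y$ at position }Z_j\quad\Longleftrightarrow\quad(h_j\bmod H,\;\Delta_j)\in R .
\end{equation}
Take $i=i(j)$. Then $r=\tau_j\bmod H=(-Lh_j)\bmod H$, and~\eqref{eq:key} reads $Z_j=P_i+\phi(r,\Delta_j)$. By Lemma~\ref{lem:rear} we have $0\leqslant i<n$, so a copy of $V$ starts at position $P_i$. The number $\phi(r,\Delta_j)$ is even and lies strictly between $0$ and $\wt(V)$. By Lemma~\ref{lem:V}, the left side of~\eqref{eq:claim} therefore holds if and only if $\phi(r,\Delta_j)\in C$. This is equivalent to the right side, because $\phi$ is injective and multiplication by $-L$ is a bijection modulo $H$.

If $T$ is valid, then~\eqref{eq:claim} applies at every time, so $T$ fits. Conversely, suppose that $T$ fits. We have $\Delta_0=0$. Whenever $|\Delta_j|\leqslant4H$, the state at time $j$ lies in $R$ by~\eqref{eq:claim}, and so $|\Delta_j|\leqslant3H$. If $j+1<n$, Lemma~\ref{lem:rear} then gives $|\Delta_{j+1}|\leqslant3H+3N\leqslant4H$. By induction every state lies in $R$.
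\end{proof}

\begin{theorem}\label{thm:PCP}
Both the Post correspondence problem and the infinite Post correspondence problem are undecidable for instances with 3 pairs of non-empty binary words.
\end{theorem}
\begin{proof}
The pairs~\eqref{eq:pairs} are computable from a walk system. By Lemmas~\ref{lem:solutions} and~\ref{lem:fits}, they have a finite solution if and only if the system has a valid closed walk, and an infinite solution if and only if it has a valid infinite walk. Apply this to the two systems that Theorem~\ref{thm:walks} gives for a triangular automaton $\A$. The first instance has a finite solution if and only if $\A$ halts. The second has an infinite solution if and only if $\A$ does not halt. The theorem follows from Lemma~\ref{lem:TM}.
\end{proof}

\subsection{Undecidability for small sets of matrices}
\begin{definition}[Mortality and scalar reachability]
Let a finite set of $d\times d$ integer matrices be given. The mortality problem asks whether some product of them, with repetitions allowed, is the zero matrix. In the scalar reachability problem we are also given an integer row vector $\xi$, an integer column vector $\eta$ and an integer $e$, and we ask whether $\xi M\eta=e$ for some such product $M$.
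\end{definition}

The reductions used below are those of~\cite{Paterson,HH01,CK,HH07,CHHN}. We include them since they are short.

\begin{corollary}
Mortality is undecidable for sets of four $3\times3$ matrices and for sets of two $9\times9$ matrices. Scalar reachability is undecidable for sets of three $3\times3$ matrices and for sets of two $5\times5$ matrices.
\end{corollary}
\begin{proof}
For a binary word $u=u_1\ldots u_l$ let $\nu(u)=\sum_i(u_i+1)3^{i-1}$. The map $\nu$ is injective and $\nu(uv)=\nu(u)+3^{|u|}\nu(v)$. For a letter $a$ and a word $w$ over $\{\px,\py,\pz\}$ put
\[
M_a=\begin{pmatrix}3^{|\tp(a)|}&0&0\\0&3^{|\bt(a)|}&0\\ \nu(\tp(a))&-\nu(\bt(a))&1\end{pmatrix},
\qquad
\eta_w=\begin{pmatrix}3^{|\tp(w)|}\\3^{|\bt(w)|}\\ \nu(\tp(w))-\nu(\bt(w))\end{pmatrix}.
\]
Then $M_a\eta_w=\eta_{wa}$. Let $\xi=(0,0,1)$ and $\eta=\eta_{\px}$, so that $\xi\eta\neq0$. Every solution of $\PCP$ begins with $\px$, since $V$ begins with $X$. So $\PCP$ has a finite solution if and only if $\xi M\eta=0$ for some product $M$ of $M_\px,M_\py,M_\pz$. This proves the claim for three $3\times3$ matrices.

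These three matrices are non-singular. Hence a product of them and the rank one matrix $M_0=\eta\xi$ is zero if and only if it has a factor $M_0MM_0$ with $M$ as above and $\xi M\eta=0$. This proves the claim for four $3\times3$ matrices.

Next let
\[
A=\begin{pmatrix}M_0&0&0\\M_\px&0&0\\M_\py&0&0\end{pmatrix},\qquad
B=\begin{pmatrix}0&I&0\\0&0&I\\M_\pz&0&0\end{pmatrix}.
\]
In any product of $A$ and $B$, each block row contains a possibly empty product of the four matrices. So if $\{A,B\}$ is mortal, then so are the four matrices. Conversely, the first block rows of $A$, $BA$, $B^2A$ and $B^3$ are $(M,0,0)$ with $M=M_0,M_\px,M_\py,M_\pz$ respectively. So a zero product of the four matrices gives a product $P$ of $A$ and $B$ whose first block row is zero, and then $AP=0$.

Finally, write the action of $M_a$ as $(v,\gamma)\mapsto(E_av,\;\gamma+\lambda_av)$ with $v\in\mathbb{Z}^2$ and $\gamma\in\mathbb{Z}$. Define two linear maps on $\mathbb{Z}^5$ by
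\begin{align*}
A'(v,v',\gamma)&=(E_\px v+E_\py v',\;0,\;\gamma+\lambda_\px v+\lambda_\py v'),\\
B'(v,v',\gamma)&=(E_\pz v',\;v,\;\gamma+\lambda_\pz v').
\end{align*}
On vectors with $v'=0$, the maps $A'$, $A'B'$ and $B'B'$ act as $M_\px$, $M_\py$ and $M_\pz$, and a single $B'$ leaves $\gamma$ unchanged. Every product of $A'$ and $B'$ splits, from the right, into these three factors and at most one leftover $B'$. So, starting from $(v,0,\gamma)$ with $(v,\gamma)=\eta$, the last coordinate can be made $0$ if and only if $\PCP$ has a finite solution.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CHHN} J.~Cassaigne, V.~Halava, T.~Harju and F.~Nicolas. Tighter undecidability bounds for matrix mortality, zero-in-the-corner problems, and more. arXiv:1404.0644, 2014.

\bibitem{CK} J.~Cassaigne and J.~Karhum\"aki. Examples of undecidable problems for 2-generator matrix semigroups. \emph{Theoret. Comput. Sci.}, 204:29--34, 1998.

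\bibitem{Claus} V.~Claus. Some remarks on PCP($k$) and related problems. \emph{Bull. EATCS}, 12:54--61, 1980.

\bibitem{DL} J.~Dong and Q.~Liu. Undecidability of infinite Post correspondence problem for instances of size 8. \emph{RAIRO Theor. Inform. Appl.}, 46:451--457, 2012.

\bibitem{EKR} A.~Ehrenfeucht, J.~Karhum\"aki and G.~Rozenberg. The (generalized) Post correspondence problem with lists consisting of two words is decidable. \emph{Theoret. Comput. Sci.}, 21:119--144, 1982.

\bibitem{FH} O.~Finkel and V.~Halava. On the complexity of the bi-infinite Post correspondence problem. arXiv:2606.10930, 2026.

\bibitem{Halava26} V.~Halava. A detailed verification of Neary's PCP(5) construction. arXiv:2611.29559, 2026.

\bibitem{HH01} V.~Halava and T.~Harju. Mortality in matrix semigroups. \emph{Amer. Math. Monthly}, 108:649--653, 2001.

\bibitem{HHH} V.~Halava, T.~Harju and M.~Hirvensalo. Binary (generalized) Post correspondence problem. \emph{Theoret. Comput. Sci.}, 276:183--204, 2002.

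\bibitem{HHK} V.~Halava, T.~Harju and J.~Karhum\"aki. Decidability of the binary infinite Post correspondence problem. \emph{Discrete Appl. Math.}, 130:521--526, 2003.

\bibitem{HH07} V.~Halava and M.~Hirvensalo. Improved matrix pair undecidability results. \emph{Acta Inform.}, 44:191--205, 2007.

\bibitem{HS} V.~Halava and V.~Salo. The Post correspondence problem with four pairs. arXiv:2612.09469, 2026.

\bibitem{Korec} I.~Korec. Generalized Pascal triangles. Decidability results. \emph{Acta Math. Univ. Comenian.}, 46/47:93--130, 1985.

\bibitem{MS} Y.~Matiyasevich and G.~S\'enizergues. Decision problems for semi-Thue systems with a few rules. \emph{Theoret. Comput. Sci.}, 330:145--169, 2005.

\bibitem{Neary13} T.~Neary. Undecidability in binary tag systems and the Post correspondence problem for four pairs of words. arXiv:1312.6700, 2013.

\bibitem{Neary15} T.~Neary. Undecidability in binary tag systems and the Post correspondence problem for five pairs of words. In \emph{STACS 2015}, LIPIcs 30, pages 649--661, 2015.

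\bibitem{Pansiot} J.-J.~Pansiot. A note on Post's correspondence problem. \emph{Inform. Process. Lett.}, 12:233, 1981.

\bibitem{Paterson} M.~S.~Paterson. Unsolvability in $3\times3$ matrices. \emph{Stud. Appl. Math.}, 49:105--107, 1970.

\bibitem{Post} E.~L.~Post. A variant of a recursively unsolvable problem. \emph{Bull. Amer. Math. Soc.}, 52:264--268, 1946.

\bibitem{QSDL} T.~Quartz, I.~O.~Shevchenko, H.~De~Sterck and J.~Liu. Mortality is undecidable for $2\times2$ integer matrices. arXiv:2611.06562, 2026.

\end{thebibliography}

\end{document}
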